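\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sp}{\mathrm{S}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem*{claim*}{Claim}

\title{The least number of minimal spheres in a Riemannian $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how few embedded minimal $2$-spheres a metric on a closed orientable $3$-manifold can have. We find the exact number for all connected sums of spherical space forms, hyperbolic manifolds and copies of $\Sp^2\times\Sp^1$. For $\Sp^2\times\Sp^1$ it is five. We also construct a metric of positive scalar curvature on $\RP^3$ with exactly one embedded minimal projective plane, so the analogue of Yau's four sphere conjecture fails there. The lower bounds come from cutting along area-minimizing spheres and applying min-max theory to the pieces. The examples rest on a weighted Choi--Wang inequality, which implies that minimal surfaces of bounded genus cannot cross a small neck placed at a generic point.
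\end{abstract}

\maketitle

\section{Main results}

Let $M$ be a closed orientable $3$-manifold. How many embedded minimal $2$-spheres must a Riemannian metric on $M$ have? For $M=\Sp^3$, Yau \cite[Problem 89]{Yau} predicted four. After the work of Simon--Smith \cite{Smith}, White \cite{White91} and Haslhofer--Ketover \cite{HK}, Wang--Zhou found four for bumpy metrics and for positive Ricci curvature \cite{WZ1}, and two for all metrics \cite{WZ2}. Proofs of the full conjecture have just appeared in \cite{Four1,Four2}. The number four is attained by metrics close to the round one \cite{White91}.

On other manifolds the topology may force stable minimal spheres or projective planes to exist. The compactness theorem of Choi--Schoen \cite{CS} is then unavailable, and the examples of Colding--De Lellis \cite{CD} show that minimal spheres can have unbounded index, even in positive scalar curvature. It is therefore not clear that a reducible manifold has a metric with only finitely many minimal spheres.

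All surfaces below are smooth and embedded. Given a finite set $F$ in a Riemannian manifold, we write $r=\operatorname{dist}(\cdot,F)$. We begin with a way of confining minimal surfaces of bounded genus.

\begin{theorem}\label{thmShield}
Let $N$ be a $3$-sphere with positive Ricci curvature and let $\gamma\geq0$. Let $F\subset N$ be a finite set that meets no closed minimal surface of genus at most $\gamma$. Then, for all small $\rho>0$, the region $\{r\geq\rho\}$ contains no compact minimal surface of genus at most $\gamma$ whose boundary is non-empty and lies in $\{r=\rho\}$.
\end{theorem}

No bound is assumed on the area or on the number of boundary curves. Hence, however one changes the metric and the topology inside the small balls, a closed minimal surface of genus at most $\gamma$ cannot pass from their inside to their outside.

The first application concerns $\RP^3$. Its linear projective planes are parametrized by $\RP^3$, just like the equators of $\Sp^3$, so the reasoning behind Yau's conjecture predicts four minimal projective planes. In positive Ricci curvature, two were found in \cite{HK} and four by Li--Wang--Yao \cite{LWY}. For bumpy metrics, \cite{LWY} gives either four projective planes, or one projective plane and two spheres, which leaves the prediction open. There are also metrics of positive scalar curvature with infinitely many minimal projective planes \cite{Res}. The prediction turns out to be false.

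\begin{theorem}\label{thmRP}
There is a metric of positive scalar curvature on $\RP^3$ that contains exactly one minimal projective plane.
\end{theorem}

For lower bounds we need to find minimal spheres in the pieces left after cutting along area-minimizing ones. We call a compact Riemannian $3$-manifold a \emph{chamber} if it is diffeomorphic to $\Sp^3$ minus finitely many balls, and each boundary component is minimal and has a contracting collar (Definition \ref{defcollar}). Strictly stable boundary components have such collars.

\begin{theorem}\label{thmChamber}
The interior of a chamber contains at least four minimal spheres.
\end{theorem}

Two spheres were obtained in \cite{WZ1} for balls, in the absence of degenerate stable spheres. When the boundary is empty, Theorem \ref{thmChamber} is the theorem of \cite{Four1,Four2}, and we claim no novelty for that case. We do not use it, since we need area bounds that are uniform along a sequence of metrics.

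We can now answer the opening question. Let $l$ be the number of summands $\Sp^2\times\Sp^1$ in the prime decomposition of $M$. Let $k$ be the number of non-trivial prime summands other than $\Sp^2\times\Sp^1$ and $\RP^3$. Put
$$
n(M)=\begin{cases} l+4 & \text{if $M$ is $\Sp^3$ or a connected sum of copies of $\Sp^2\times\Sp^1$,}\\ l+\max\{k-1,0\} & \text{otherwise.}\end{cases}
$$

\begin{theorem}\label{thmCount}
Let $M$ be a closed connected orientable $3$-manifold.
\begin{enumerate}
\item Every metric on $M$ has at least $n(M)$ minimal spheres.
\item If every aspherical prime summand of $M$ is hyperbolic, then some metric on $M$ has exactly $n(M)$ minimal spheres. If there is no aspherical summand, this metric can be chosen with positive scalar curvature.
\end{enumerate}
\end{theorem}

In particular, the question is settled for every closed orientable $3$-manifold that admits positive scalar curvature. In the second line of the definition of $n(M)$, item (1) is a quick consequence of the work of Meeks--Yau \cite{MY}. What is new is the bound $l+4$ for $l\geq1$, and the sharpness of both bounds.

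We record two further consequences.

\begin{corollary}\label{corMore}\
\begin{enumerate}
\item A $3$-sphere with a strictly stable minimal sphere contains at least nine minimal spheres, and there are examples with exactly nine.
\item For each $\gamma\geq0$, the $3$-ball has a metric with positive scalar curvature and totally geodesic boundary that contains no free boundary minimal surface of genus at most $\gamma$.
\end{enumerate}
\end{corollary}

Item (1) improves the bound of five from \cite{WZ1} to the optimal one. Item (2) shows that the problem of finding three free boundary minimal disks in a $3$-ball \cite[Problem 2]{SSWZ} requires a hypothesis on the boundary. When the boundary is strictly mean-convex, a disk exists by \cite{SSWZ}.

\begin{remark}
We do not know whether Theorem \ref{thmCount}(2) holds for all $M$ having non-hyperbolic aspherical summands.
\end{remark}

\section{Examples, ideas and organization}

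Take a nearly round $3$-sphere with exactly four minimal spheres, and attach a thin handle at two points lying on none of them. The handle is foliated by spheres whose mean curvature vectors point towards a minimal waist. By Theorem \ref{thmShield} no minimal sphere crosses the mouth of the handle, and by the maximum principle the waist is the only one inside it. This is a metric on $\Sp^2\times\Sp^1$ with five minimal spheres. If instead we attach half a handle and fold its waist by the antipodal map, we get the metric of Theorem \ref{thmRP}. The position of the point matters. Done symmetrically on the round sphere, the same construction has a two-parameter family of totally geodesic projective planes running through the neck.

The difficulty in Theorem \ref{thmShield} is the missing area bound. For closed surfaces it follows from the eigenvalue estimate of Choi--Wang \cite{CW}, which rests on Reilly's formula. We use instead the weighted Reilly formula of Li--Xia \cite{LX}, with a weight that behaves like $1+\delta\log r$ near $F$. Since $\log r$ is almost subharmonic on minimal surfaces, the weight can decrease to zero before the surface reaches its boundary, while the curvature term stays positive. Weighted Choi--Wang inequalities for closed surfaces are known, see for instance \cite{CMZ}. The point here is that the weight vanishes. This is carried out in Section \ref{secShield}, and the examples are assembled in Section \ref{secNecks}.

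Our proof of the lower bound resembles the construction of foliations by Guaraco--Lima--Vargas Pallete \cite[Section 7]{GLV}. They cut a fibered manifold along a non-separating area-minimizer and sort the collars of stable surfaces into contracting and expanding ones. They then fill each piece, using min-max theory and mean curvature flow, with leaves that are either minimal or have non-vanishing mean curvature. We cut and sort in a similar way, and we use their convergence theorem for the flow to show that minimal spheres in an innermost piece intersect. The necks in our examples also carry a foliation of this kind.

Two obstacles arise in Theorem \ref{thmChamber}. The first is that min-max may return a multiple of a degenerate stable sphere with expanding collars. In Section \ref{secStack} we show that such a sphere, of area $A$, produces critical values in $(mA,mA+C/m]$ for every large $m$. We use stacks of parallel sheets joined by necks, as Wang--Zhou do in \cite{WZ2}, and obtain the strict inequality from a linking argument. This step may overlap with the treatment of the closed case in \cite{Four1,Four2}. The second obstacle is that min-max may return the boundary. Following Song \cite{Song} and \cite{WZ1}, in Section \ref{secChamber} we attach long tapered cylinders, and we show that all four widths stay bounded as the cylinders lengthen. Section \ref{secCount} contains the final count.

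\section{Minimal surfaces outside small balls}\label{secShield}

Let $F$ be a finite subset of a closed Riemannian $3$-manifold $N$. By a \emph{$\rho$-surface} we mean a non-empty compact minimal surface $\Sigma\subset\{r\geq\rho\}$ with $\partial\Sigma\subset\{r=\rho\}$. It may be disconnected, and its boundary may be empty.

If a $2$-plane $\Pi$ near $F$ has unit normal $\nu$ and $a=\langle\nu,\nabla r\rangle$, then
$$\tr_\Pi\nabla^2r=\frac{1+a^2}{r}+O(r),\qquad \tr_\Pi\nabla^2\log r=\frac{2a^2}{r^2}+O(1).$$
So we can fix a small $r_1>0$ such that $\{r\leq2r_1\}$ is a union of disjoint balls on which $r^2$ is strictly convex, and
\begin{equation}\label{eqlog}
\tr_\Pi\nabla^2(\log r+r)\geq\frac1{2r}\qquad\text{for } 0<r\leq r_1 \text{ and all }\Pi.
\end{equation}
By the maximum principle, every component of a $\rho$-surface with $\rho<r_1$ meets $\{r\geq r_1\}$.

\begin{proposition}\label{propArea}
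Let $N$ be a $3$-sphere with positive Ricci curvature. There are $\rho_0,C>0$ such that every $\rho$-surface $\Sigma$ with $\rho<\rho_0$ is connected. If $\Sigma$ has genus at most $\gamma$, then
$$\Area(\Sigma\cap\{r\leq s\})\leq C(\gamma+1)s^2\qquad\text{for all }s>0.$$
\end{proposition}

\begin{proof}
Let $G\leq0$ be a smooth function on $N\setminus F$ equal to $\log r+r$ on $\{r\leq r_1\}$. For $c\in[0,1/4]$ put
$$V=1-c+\delta G,\qquad Q=V\Ric+(\Delta V)g-\nabla^2V.$$
For a unit vector $e$ we have $Q(e,e)=V\Ric(e,e)+\delta\tr_{e^\perp}\nabla^2G$. Fix $\delta>0$ so small that $V\geq1/2$ and $Q>0$ on $\{r\geq r_1/2\}$, for all $c$. By \eqref{eqlog}, $Q\geq(\delta/2r_1)g$ on $\{r\leq r_1\}\cap\{V\geq0\}$. Hence there is $\kappa>0$, independent of $c$, with
$$Q\geq\kappa g\qquad\text{on }U:=\{V>0\}.$$
The set $U$ is the complement of small closed balls around $F$, and $dV\neq0$ on $\partial U$. Let $\rho_0$ be the radius of these balls when $c=0$.

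Given $\Sigma$, choose $c$ so that $\Sigma$ is transverse to $\partial U$, and put $\Sigma^\circ=\Sigma\cap U$. As $U$ is simply connected, $U\setminus\Sigma^\circ$ is a disjoint union of two open sets $U_\pm$, lying on opposite sides of $\Sigma^\circ$ at each of its points.

For $Y=U$ or $Y=\Sigma^\circ$, let $\mathcal H(Y)=\{\varphi: V\varphi\in H^1_0(Y)\}$. This space contains the functions that are smooth up to the boundary. By Hardy's inequality, its elements satisfy $\varphi\in L^2$ and $V\nabla\varphi\in L^2$. With $f=V\varphi$,
$$\int_YV^2|\nabla\varphi|^2=\int_Y|\nabla f|^2+\frac{\Delta_YV}{V}f^2 .$$
Since $\int f^2/V\leq\|f\|_{L^2}\|f/V\|_{L^2}$, the form $\int f^2/V$ is compact on $H^1_0(Y)$. Therefore the problem
$$-\dv_\Sigma(V^2\nabla z)=\lambda Vz,\qquad z\in\mathcal H(\Sigma^\circ),$$
has discrete spectrum $0=\lambda_0\leq\lambda_1\leq\cdots$, with the constants belonging to $\lambda_0$.

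\begin{claim*}
$\lambda_1\geq\kappa/2$.
\end{claim*}

Let $z$ be an eigenfunction for $\lambda=\lambda_1$ with $\int Vz=0$. Then $\Delta_\Sigma(Vz)=(\Delta_\Sigma V-\lambda)z\in L^2$, so $Vz\in H^2(\Sigma^\circ)$. By transversality, $Vz$ extends to a function in $H^2(U)\cap H^1_0(U)$.

Let $\varphi\in\mathcal H(U)$ minimize $E=\int_UV^2|\nabla\varphi|^2$ among the functions equal to $z$ on $\Sigma^\circ$. It exists because this form is a compact perturbation of the Dirichlet form and vanishes only on constants. As $z$ is not constant, $E>0$. In $U_\pm$ the function $f=V\varphi$ solves $\Delta f=\varphi\Delta V\in L^2$, and it has the boundary values of an $H^2$ function. Near each boundary point, $U_\pm$ is diffeomorphic to a half-space or to a convex wedge. Hence $f\in H^2(U_\pm)$, by the regularity of the Dirichlet problem in convex domains \cite[Theorem 3.2.1.2]{Grisvard}. Also, $\varphi$ is smooth up to $\Sigma^\circ$ from each side.

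On $U_\pm$ define
$$T=\nabla^2f-\varphi\nabla^2V=V\nabla^2\varphi+dV\otimes d\varphi+d\varphi\otimes dV .$$
Then $T\in L^2$ and $\tr T=0$. The identity $\dv\nabla^2h-d\Delta h=\Ric(\nabla h,\cdot)$, applied to $f$ and to $V$, gives $\dv T=Q(\nabla\varphi,\cdot)$. Consequently
\begin{equation}\label{eqBochner}
\dv\big(V^2T(\nabla\varphi)\big)=V|T|^2+V^2Q(\nabla\varphi,\nabla\varphi)\geq\kappa V^2|\nabla\varphi|^2 .
\end{equation}

Let $\nu$ be the outer normal of $U_+$ or $U_-$ along $\Sigma^\circ$. Let $u=\partial_\nu\varphi$ and $\mathrm{II}(X,X)=\langle\nabla_X\nu,X\rangle$. Since $\tr T=0$ and $\Sigma$ is minimal,
\begin{align*}
T(\nu,\nu)&=-V^{-1}\dv_\Sigma(V^2\nabla z)=\lambda z,\\
T(\nabla z,\nu)&=\langle\nabla z,\nabla(Vu)\rangle+(\partial_\nu V)|\nabla z|^2-V\,\mathrm{II}(\nabla z,\nabla z).
\end{align*}
The last two terms change sign with $\nu$. So if $j=u_++u_-$, the sum of the two fluxes $V^2T(\nabla\varphi,\nu_\pm)$ is
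$$\lambda V^2jz+V^2\langle\nabla z,\nabla(Vj)\rangle .$$
Note that $Vj=\partial_{\nu_+}f+\partial_{\nu_-}f\in L^2(\Sigma^\circ)$ by the trace theorem.

Let $\eta$ be a cutoff with $\eta=0$ on $\{V\leq\e\}$, $\eta=1$ on $\{V\geq2\e\}$ and $V|\nabla\eta|\leq C$. Multiply \eqref{eqBochner} by $\eta$, integrate over $U_+\cup U_-$, and integrate by parts once on $\Sigma^\circ$. This gives
$$\kappa\int_U\eta V^2|\nabla\varphi|^2\leq2\lambda\int_{\Sigma^\circ}\eta V^2jz-\int_{\Sigma^\circ}V^3j\langle\nabla z,\nabla\eta\rangle-\int_UV^2T(\nabla\varphi,\nabla\eta).$$
Since $\dv(V^2\nabla\varphi)=0$ in $U_\pm$, we also have
$$\int_{\Sigma^\circ}\eta V^2jz=\int_U\eta V^2|\nabla\varphi|^2+\int_UV^2\varphi\langle\nabla\varphi,\nabla\eta\rangle .$$
The three integrands containing $\nabla\eta$ are supported in $\{V\leq2\e\}$. They are bounded by constant multiples of the integrable functions $|Vj||V\nabla z|$, $|T||V\nabla\varphi|$ and $|\varphi||V\nabla\varphi|$. Letting $\e\to0$ yields $\kappa E\leq2\lambda E$, and the claim follows.

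In particular $\lambda_1>0$, so $\Sigma^\circ$ is connected. Every component of $\Sigma$ meets $U$, so $\Sigma$ is connected.

We now argue as Hersch and Yang--Yau do \cite{YY}. The surface $\Sigma^\circ$ embeds conformally in a closed Riemann surface of genus at most $\gamma$, which has a holomorphic map $\Psi$ to $\Sp^2\subset\R^3$ of degree between $1$ and $\gamma+1$. After a M\"obius transformation we have $\int_{\Sigma^\circ}V\Psi=0$. Testing with the components of $\Psi$ and using $V\leq1$,
$$\frac\kappa2\int_{\Sigma^\circ}V\leq\int_{\Sigma^\circ}V^2|\nabla\Psi|^2\leq8\pi(\gamma+1).$$
This bounds the area of $\Sigma\cap\{r\geq r_1/2\}$.

Finally, put $a(s)=\Area(\Sigma\cap\{r\leq s\})$ and apply the divergence theorem to $r\nabla r$. The contribution of $\partial\Sigma$ is non-positive, so $(2-Cs^2)a(s)\leq sa'(s)$ for almost every $s\leq r_1$. Integrating over $[r_1/2,r_1]$ bounds $a(r_1/2)$. The same inequality says that $e^{Cs^2}a(s)/s^2$ is non-decreasing, which completes the proof.
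\end{proof}

We will use the following compactness theorem in the form given by White.

\begin{theorem}\label{thmCompact}\cite[Theorem 1.1]{White18}
Let $g_i\to g$ smoothly on a $3$-manifold, and let $\Sigma_i$ be properly embedded $g_i$-minimal surfaces with locally uniformly bounded area and genus. A subsequence converges to a smooth properly embedded $g$-minimal surface. Along each component of the limit, the convergence is either smooth with multiplicity one, or smooth with higher multiplicity away from a discrete set. In the second case the component is stable if it is two-sided.
\end{theorem}

\subsection{Proof of Theorem \ref{thmShield}}

\begin{proof}
Suppose there are $\rho_i$-surfaces $\Sigma_i$ of genus at most $\gamma$ with non-empty boundary, where $\rho_i\to0$. By Proposition \ref{propArea} and Theorem \ref{thmCompact}, a subsequence converges in $N\setminus F$ to a properly embedded minimal surface $\Sigma$ with $\Area(\Sigma\cap\{r\leq s\})\leq Cs^2$. Each $\Sigma_i$ is connected and meets both $\{r=\rho_i\}$ and $\{r\geq r_1\}$. Hence $\Sigma$ accumulates at some point of $F$.

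The surface $\Sigma$ is two-sided, because $N\setminus F$ is simply connected. By the quadratic area bound, logarithmic cutoffs around $F$ have arbitrarily small Dirichlet energy on $\Sigma$. Since $\Ric>0$, no component of $\Sigma$ is stable. So the convergence is smooth with multiplicity one, and $\Sigma$ has genus at most $\gamma$. The area bound also shows that $\Sigma$ is stationary in all of $N$.

\begin{claim*}
The closure of $\Sigma$ is a smooth embedded surface.
\end{claim*}

Let $x\in F\cap\overline\Sigma$. By Theorem \ref{thmCompact}, the support of a tangent cone at $x$ is smooth away from the origin, so it is a plane. Its multiplicity is the density $m_x$. The rescaled surfaces converge to it smoothly away from a discrete set. So there are arbitrarily small spheres around $x$ that meet $\Sigma$ in $m_x$ curves, of uniformly bounded total geodesic curvature.

Remove such balls around all these points $x$. What remains of $\Sigma$ has Euler characteristic at least $-2\gamma-\sum m_x$ and bounded area. The Gauss equation and the Gauss--Bonnet theorem then bound the integral of $|\mathrm{II}|^2$ on it, independently of the radii. Thus $\int_\Sigma|\mathrm{II}|^2<\infty$.

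The small total curvature estimate of \cite{CS} now gives $r|\mathrm{II}|\to0$ at $x$. Hence, near $x$, the surface $\Sigma$ consists of $m_x$ disjoint annuli, each of density one at $x$. By Allard's theorem each annulus extends to a smooth minimal disk. Two minimal disks cannot meet at a single interior point only, so $m_x=1$. This proves the claim.

We have found a closed minimal surface of genus at most $\gamma$ through a point of $F$, contrary to the hypothesis.
\end{proof}

For the other space forms the position of $F$ plays no role. We call a surface \emph{planar} if each of its components embeds in $\Sp^2$.

\begin{lemma}\label{lemForms}
Let $N\neq\Sp^3$ be a closed $3$-manifold of constant curvature $1$ or $-1$, and let $F\subset N$ be finite. For all small $\rho$ there are no planar $\rho$-surfaces.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a connected planar $\rho$-surface. Its fundamental group is generated by its boundary curves, which are null-homotopic in $N$. So $\Sigma$ lifts homeomorphically to the universal cover, and distinct lifts are disjoint. Let $\widetilde F$ be the preimage of $F$. In the spherical case, two lifts form a disconnected $\rho$-surface in $\Sp^3$, which contradicts Proposition \ref{propArea}.

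In the hyperbolic case let $h=\cosh\operatorname{dist}(o,\cdot)$ for a point $o\in\mathbb H^3$, so that $\nabla^2h=hg$. For $x\in\widetilde F$ let $G_x=\zeta(r)(\log r+r)$ on the ball of radius $2r_1$ around $x$, and $G_x=0$ elsewhere. Here $\zeta$ is a cutoff equal to $1$ for $r\leq r_1$ and to $0$ near $r=2r_1$. By \eqref{eqlog}, $\tr_\Pi\nabla^2G_x\geq-C$. We may assume $h(x)/2\leq h\leq2h(x)$ on that ball. For small $\delta>0$, the function
$$\psi=h+\delta\sum_{x\in\widetilde F}h(x)G_x$$
is then strictly subharmonic on every minimal surface, and positive on $\{r\geq r_1\}$. For small $\rho$ it is negative on $\{r=\rho\}$. A lift of $\Sigma$ is compact and meets $\{r\geq r_1\}$, so $\psi$ has an interior maximum on it. This is impossible.
\end{proof}

\section{Necks and connected sums}\label{secNecks}

The next lemma replaces small balls by the foliated half necks described in Section 2.

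\begin{lemma}\label{lemNeck}
Consider finitely many small geodesic balls in Riemannian $3$-manifolds. Each can be replaced by a cylinder $\Sp^2\times[0,s_1]$ with a metric $ds^2+g_s$, attached smoothly along $s=s_1$, so that:
\begin{enumerate}
\item the area form of $g_s$ has positive $s$-derivative for $s>0$;
\item $g_s=(a+bs^2)g_{\Sp^2}$ near $s=0$, with the same constants $a,b>0$ for all the balls.
\end{enumerate}
If the original metrics have positive scalar curvature, the new ones can be chosen to have it too.
\end{lemma}

\begin{proof}
Write the metric on a ball as $dr^2+h_r$. Replace it by $ds^2+h_{r(s)}$, where $r(s)$ is non-decreasing, has slope one near the outer end, and equals a small constant $r_*$ near the inner end. By Gromov--Lawson \cite{GL}, this can be done preserving positive scalar curvature, with $r_*$ as small as we wish.

The metric $r_*^{-2}h_{r_*}$ is smoothly close to $g_{\Sp^2}$. Write $h_{r_*}=Jh'$, where $h'$ has the area form of $g_{\Sp^2}$. Deform $J$ linearly to $\min J$, and $h'$ to $g_{\Sp^2}$ through nearby metrics with that same area form. Then scale down to $a_0g_{\Sp^2}$, with a small $a_0$ common to all the balls. Along this path the Gauss curvature is positive and the area form does not increase. Running through it slowly on a further cylinder, which ends as a product, preserves positive scalar curvature.

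Put $s=0$ at the inner end. Take $w(s)$ non-decreasing, equal to $s^2-1$ near $0$ and to $0$ near the outer end. Require $w'>0$ for $s>0$, except on a final interval where $r(s)$ has slope one. Multiplying the cross-sections by $1+\e w$, with $\e>0$ small, gives (1) and (2).
\end{proof}

Fix a nearly round metric on $\Sp^3$ with exactly four minimal spheres \cite{White91}, and call this manifold $N_0$. A \emph{block} is either a copy of $N_0$ with a finite set $F$ disjoint from its four minimal spheres, or a pair $(N,F)$ as in Lemma \ref{lemForms}.

Given finitely many blocks, choose $\rho$ so that Theorem \ref{thmShield}, with $\gamma=0$, and Lemma \ref{lemForms} apply to all radii up to $2\rho$. We also require that the four spheres in each copy of $N_0$ avoid $\{r\leq2\rho\}$. Apply Lemma \ref{lemNeck} to the balls $\{r\leq\rho\}$. Each new boundary sphere $\{s=0\}$ is then either glued isometrically to another one, forming a \emph{neck}, or glued to itself by the antipodal map, forming a \emph{twisted neck}. By (2) the resulting metric is smooth. A twisted neck adds a summand $\RP^3$. We call $\{s=0\}$ the \emph{waist}. It is a strictly stable minimal sphere in a neck, and a minimal projective plane in a twisted neck.

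\begin{proposition}\label{propAssembled}
In a manifold assembled in this way, the minimal spheres are exactly the waists of the untwisted necks and the four spheres in each copy of $N_0$. If all blocks are copies of $N_0$, the minimal projective planes are exactly the waists of the twisted necks.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a minimal sphere. Choose $\rho'\in(\rho,2\rho)$ so that $\Sigma$ is transverse to $\{r=\rho'\}$ in every block. A component of $\Sigma\cap\{r\geq\rho'\}$ is a planar $\rho'$-surface. By Theorem \ref{thmShield} and Lemma \ref{lemForms}, it must be closed and lie in a copy of $N_0$. So it is one of the four spheres there.

If there is no such component, then $\Sigma$ lies in one neck, extended up to $r=\rho'$. The levels $s>0$ of the extended neck have mean curvature vector pointing strictly towards the waist. By the maximum principle, the maximum of $s$ on $\Sigma$ is zero. Hence $\Sigma$ is the waist.

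Now let $\Sigma$ be a minimal projective plane, and let all blocks be copies of $N_0$. The regions $\{r\geq\rho'\}$ are simply connected, so the components of $\Sigma\cap\{r\geq\rho'\}$ are orientable. An orientable subsurface of $\RP^2$ is planar and has boundary. Theorem \ref{thmShield} excludes such components, and we conclude as before.
\end{proof}

\subsection{Proof of Theorem \ref{thmRP}}

\begin{proof}
Use one copy of $N_0$, with $F$ a single point, and one twisted neck of positive scalar curvature. The result is diffeomorphic to $\RP^3$. By Proposition \ref{propAssembled}, the waist is its only minimal projective plane.
\end{proof}

\section{Min-max near an expanding sphere}\label{secStack}

A two-sided stable minimal sphere $\Sigma$ has a neighborhood $\Sigma\times[-\delta,\delta]$ in which each leaf $\Sigma\times\{t\}$ is minimal or has nowhere vanishing mean curvature, see \cite[Lemma 7.4]{GLV}. If only finitely many leaves are minimal, we may assume that $\Sigma$ is the only one. Each half of the neighborhood is then of one of the following types, as in \cite{Song} and \cite[Definition 7.5]{GLV}.

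\begin{definition}\label{defcollar}
A foliated collar on one side of a minimal surface $\Sigma$ is \emph{contracting} if the mean curvature vectors of all leaves other than $\Sigma$ are nowhere zero and point towards $\Sigma$. It is \emph{expanding} if they are nowhere zero and point away from $\Sigma$. A stable minimal sphere is called expanding if it has a foliated neighborhood whose two halves are expanding.
\end{definition}

Pushing by the first eigenfunction of the Jacobi operator shows that strictly stable spheres have contracting collars, and unstable spheres have expanding collars. In a collar we always use coordinates in which
$$g=u^2dt^2+g_t,\qquad dA_{g_t}=J\,dA_{g_0}.$$
Then $\partial_t\log J=uH$, where $H$ is the mean curvature of the leaves.

We recall what we need from Simon--Smith theory. Let $\mathcal E$ be the space of pairs $(S,\Omega)$, where $S\subset\Sp^3$ is a sphere and $\Omega$ is one of the two regions it bounds, with the smooth topology. The space of unoriented spheres, together with degenerate ones, has a relative mod $2$ class $\alpha$ of degree one with $\alpha^4\neq0$. The width $L_i$, for $1\leq i\leq4$, is the infimum of the maximal area of the families that detect $\alpha^i$. The round spheres $\{\langle x,v\rangle=\tau\}$, with $(v,\tau)\in(\Sp^3\times[-1,1])/\pm$, form a family detecting $\alpha^4$.

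\begin{theorem}\label{thmMinmax}\cite[Theorem 7.3 and Section 8]{WZ1}
Let $M$ be a Riemannian $3$-sphere.
\begin{enumerate}
\item Let $\Phi$ be a continuous map from a cube $Y$ to $\mathcal E$. Let $L$ be the infimum of the maximal area over the maps homotopic to $\Phi$ relative to $\partial Y$. If $L>\max_{\partial Y}\Area(\Phi)$, then $L=\sum m_j\Area(\Gamma_j)$ for some pairwise disjoint minimal spheres $\Gamma_j$ and positive integers $m_j$.
\item Each $L_i$ is a sum of this form, with $m_j=1$ whenever $\Gamma_j$ is unstable.
\item If there are only finitely many minimal spheres of area at most $L_4$, then $0<L_1<L_2<L_3<L_4$.
\end{enumerate}
\end{theorem}

Item (3) is the Lusternik--Schnirelmann inequality. It is stated in \cite{WZ1} assuming that there are finitely many minimal spheres in total, but its proof involves only varifolds whose mass is one of the $L_i$.

For the rest of this section, $\Sigma$ is an expanding stable sphere of area $A$ in a Riemannian $3$-sphere. Since $tH\leq0$, the Jacobi operator applied to $u$, which is $\partial_tH|_{t=0}$, is non-positive. Multiplying by $u$ and using stability shows that it vanishes. Hence $H=O(t^2)$ and
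$$1-C|t|^3\leq J\leq1,\qquad J<1\text{ for }t\neq0 .$$
After rescaling $t$ we may assume $u^2g_t\geq g_0$. Then areas for $g$ are at least $J$ times areas for the product metric $\hat g=dt^2+g_0$, pointwise.

Fix $m\geq1$. For small $\ell>0$ put
$$\e=\ell^{5/2},\qquad I_j=[j\ell,(j+1)\ell]\quad(0\leq j\leq2m).$$
For a region $\Omega$, let $w(t)$ be the $g_0$-area of $\{x:(x,t)\in\Omega\}$. Put $w_i=A-w$ for even $i$ and $w_i=w$ for odd $i$. Define
$$D(\Omega)=\max_{0\leq i\leq m}\frac1\ell\int_{I_{2i}}w_i,\qquad b_i(\Omega)=\frac1\ell\int_{I_{2i-1}}w-\frac A2\quad(1\leq i\leq m).$$
Thus $D$ is small when $\Omega$ alternately fills and avoids the even slabs. The vector $b=(b_1,\dots,b_m)$ records the heights of the sheets between them. The next lemma says that, with the heights fixed, opening a neck costs a definite amount of area.

\begin{lemma}\label{lemBarrier}
Let $\ell$ be small, depending on $m$ and the collar. Let $\Omega$ be a smooth region with $D(\Omega)<2\e$. Then:
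\begin{enumerate}
\item $\Area(\partial\Omega)\geq mA-(4m+1)\e$.
\item If $\Area(\partial\Omega)<mA+\e/2$ and $|b_i(\Omega)|<A/4$ for all $i$, then $D(\Omega)\leq\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses are open and the conclusions closed, so we may assume that $t$ is a Morse function on $\partial\Omega$. Then $w$ is absolutely continuous on $I=\bigcup I_j$. Let $P(t)$ be the $g_0$-length of $\partial\Omega\cap(\Sigma\times\{t\})$, and let $\bar w=\min\{w,A-w\}$. The isoperimetric inequality on $\Sigma$ gives $P\geq c\sqrt{\bar w}$. By the coarea formula and the comparison with $\hat g$,
$$\mathcal A:=\int_I\sqrt{(w')^2+P^2}\,dt\leq(1+C\ell^3)\Area(\partial\Omega).$$
Choose $s_i\in I_{2i}$ with $w_i(s_i)<2\e$. Between $s_{i-1}$ and $s_i$, the function $w$ crosses the interval $[2\e,A-2\e]$. So $\mathcal A\geq\int|w'|\geq m(A-4\e)$. As $\ell^3=o(\e)$, this proves (1).

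Under the hypotheses of (2) we have $\mathcal A<mA+\e$. Put $\theta^2=\min\{1,\e/(2\bar w)\}$, regarded as a function of $w$. Then $\int_0^A\theta^2\,dw\leq C\e\log(1/\e)$, and
$$\sqrt{(w')^2+P^2}\geq(1-\theta^2)|w'|+\theta P .$$
Because of the $m$ crossings, the first term on the right integrates to at least $mA-C\e\log(1/\e)$. The second term is at least $c\sqrt{\e/2}$ on the set $B=\{t\in I:\bar w\geq\e/2\}$. Therefore
$$|B|\leq C\sqrt\e\log(1/\e)=o(\ell).$$
Since $|b_i|<A/4$, each odd interval must then contain a point where $w<\e/2$ and a point where $w>A-\e/2$.

Let $s\in I_{2i}$. In each odd interval adjacent to $I_{2i}$, choose a point where $w_i<\e/2$. Estimate the variation of $w$ using these points, the point $s$, and the points $s_j$ with $j\neq i$. We get
$$mA+\e>\int_I|w'|\geq m(A-4\e)+w_i(s)-\e/2 .$$
Hence $w_i\leq(4m+2)\e$ on $I_{2i}$, and in particular $w_i=\bar w$ there. The average of $w_i$ over $I_{2i}$ is therefore at most $\e/2+(4m+2)\e|B|/\ell\leq\e$.
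\end{proof}

\begin{proposition}\label{propStack}
There are $m_0$ and $C_0$, depending only on the metric in the collar of $\Sigma$, with the following property. For each $m\geq m_0$ there are pairwise disjoint minimal spheres $\Gamma_j$ and positive integers $m_j$ with
$$mA<\sum m_j\Area(\Gamma_j)\leq mA+C_0/m .$$
\end{proposition}

\begin{proof}
Fix two points of $(\Sigma,g_0)$, and a radius $R_0$ such that the geodesic disks of radius $2R_0$ around them are smooth, disjoint and of area less than $A/8$. We will choose $m$ first, then $\ell$, and then small numbers $\sigma<\ell/2$ and $R_*<R_0$. Consider the simplex
$$\Delta=\{\mathbf t\in\R^m:\ -\delta\leq t_1,\quad h_i:=t_{i+1}-t_i\geq\sigma,\quad t_m\leq\delta\}.$$
Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,\sigma]$ and to $0$ on $[2\sigma,\infty)$. For $(\mathbf t,\tau)\in Y=\Delta\times[0,1]$ and $1\leq i\leq m-1$ put
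$$R=\max\{R_*,\tau R_0\},\qquad R_i=\max\{R,\chi(h_i)R_0\}.$$
Let $D_i$ be the disk of radius $R_i$ around the first point if $i$ is odd, and around the second if $i$ is even. Let $D_0=D_m=\emptyset$. The union of the sheets $(\Sigma\setminus(D_{i-1}\cup D_i))\times\{t_i\}$ and the tubes $\partial D_i\times[t_i,t_{i+1}]$ is a sphere with corners. We take the region it bounds on the side of $\{t<t_1\}$.

In polar coordinates on the disks, each corner is a right angle times a circle. Round all corners with one fixed profile, at a scale much smaller than $\sigma$, $R_*$ and $\e\ell$. This gives a continuous map $\Phi:Y\to\mathcal E$. The rounding changes the area, $D$ and $b$ by arbitrarily small amounts.

Put $\mathcal F(t)=A-\Area(\Sigma\times\{t\})\geq0$. With constants $c,C$ depending only on the collar, the area before rounding is at most
$$mA-\sum_i\mathcal F(t_i)+\sum_i(CR_ih_i-cR_i^2).$$
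We have $R_i=R$ unless $h_i\leq2\sigma$, so $\sum R_ih_i\leq2\delta R+2mR_0\sigma$. Also $\sum R_i^2\geq(m-2)R^2+\max R_i^2$, and
$$2C\delta R-c(m-2)R^2\leq\beta_m:=\frac{C^2\delta^2}{c(m-2)} .$$
So, if $\sigma$ and the rounding are small enough,
\begin{equation}\label{eqStack}
\Area(\Phi)\leq mA-\sum_i\mathcal F(t_i)-c\max_iR_i^2+\min\{\beta_m,2C\delta R\}+\e/8 .
\end{equation}
Put $\omega=\min\{\mathcal F(\delta),\mathcal F(-\delta),cR_0^2\}>0$, and take $m$ so large that $\beta_m\leq\omega/4$. Take $\ell$ so small that Lemma \ref{lemBarrier} holds, $(2m+1)\ell<\delta$ and $(4m+1)\e<\beta_m$.

At a point of $Y'=(\partial\Delta\times[0,1])\cup(\Delta\times\{1\})$, either $t_1=-\delta$, or $t_m=\delta$, or some $R_i$ equals $R_0$. By \eqref{eqStack}, the area on $Y'$ is at most $mA-\omega/2$. On $\Delta\times\{0\}$ it is at most $mA+\e/4$, if $R_*$ is small. On all of $Y$ it is at most $mA+2\beta_m$.

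\begin{claim*}
Every continuous $\Psi:Y\to\mathcal E$ that agrees with $\Phi$ on $\partial Y$ has maximal area at least $mA+\e/2$.
\end{claim*}

Suppose not, and regard $D$ and $b$ as continuous functions on $Y$ through $\Psi$. By Lemma \ref{lemBarrier}(1), the open set $O=\{D<2\e\}$ does not meet $Y'$. By Lemma \ref{lemBarrier}(2), the zero set of $b$ in $O$ equals $\{b=0,\ D\leq\e\}$, so it is compact. By homotopy invariance, the Brouwer degree of $b$ over $0$ on $O\cap\{\tau=0\}$ equals its degree on $O\cap\{\tau=1\}=\emptyset$. So this degree is zero.

We now compute it directly at $\tau=0$, where $\Psi=\Phi$. If the interior of $I_{2i-1}$ contains none of the heights $t_j$, then $|b_i|>A/4$. So all zeros of $b$ lie in the interior of the cube $Z=\prod I_{2i-1}\subset\inte\Delta$. On $Z$ all gaps are at least $\ell>2\sigma$, so every $R_i$ equals $R_*$. For small $R_*$ it follows that $D<2\e$ on $Z$. It also follows that $b_i$ is uniformly close on $Z$ to $(-1)^{i-1}A(t_i-c_i)/\ell$, where $c_i$ is the midpoint of $I_{2i-1}$. The degree is therefore $\pm1$. This contradiction proves the claim.

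The width of $\Phi$ relative to $\partial Y$ thus lies in $[mA+\e/2,\,mA+2\beta_m]$, and it exceeds all areas on $\partial Y$. Theorem \ref{thmMinmax}(1) completes the proof.
\end{proof}

\section{Minimal spheres in chambers}\label{secChamber}

Let $(X,g)$ be a chamber. We first close it up without creating new minimal surfaces of small area.

\begin{proposition}\label{propCap}
There are Riemannian $3$-spheres $(M_j,g_j)$, each containing $X$, such that:
\begin{enumerate}
\item Every compact subset of $\inte X$ has a neighborhood on which $g_j=g$ for all large $j$.
\item For each $\Lambda$ there is a compact set in $\inte X$ that contains, for all large $j$, every closed minimal surface of $M_j$ of area at most $\Lambda$.
\item $\sup_jL_4(M_j)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\partial X=\emptyset$, take $M_j=X$. Otherwise we perform the following construction at every boundary component $\Gamma$.

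Write the contracting collar as $\Gamma\times[-\delta,0]$. Then $\partial_tJ<0$ for $t<0$, while $J=1$ and $\partial_tJ=0$ at $t=0$. Extend $J$ to a positive function on $X$ and put $\bar g=g/J$. In the collar $\bar g=\bar u^2dt^2+k_t$, where all the $k_t$ have the same area form. Extend $\bar g$ smoothly in this form to $\Gamma\times[0,\infty)$, with $\bar u=1$ and $k_t=k$ a fixed round metric for $t\geq1$. This is possible by Moser's theorem on area forms.

Fix a function $\lambda(s)$ with $\lambda=1$ for $s\leq0$ and $\lambda'<0$ on $(0,s_1)$, such that $ds^2+\lambda(s)k$ closes up smoothly at $s=s_1$. Let $(M_j,\bar g_j)$ be obtained by using the cap $dt^2+\lambda(t-j)k$ for $t\geq j$.

Let $\vartheta:\R\to(-\infty,0)$ be smooth with $\vartheta'>0$, $\vartheta(t)=t$ for $t\leq-1$, and $\vartheta(t)=-e^{-t}$ for $t\geq1$. Let $\chi$ be a cutoff equal to $0$ for $s\leq s_1/3$ and to $1$ for $s\geq2s_1/3$. Define $g_j=J_j\bar g_j$, where $J_j=J$ outside the collars and ends, and on them
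$$J_j(x,t)=J\big(x,\vartheta(jt)/j\big)^{1-\chi(t-j)} .$$
Then $g_j=g$ for $t\leq-1/j$, which gives (1). On the support of $\chi'(t-j)$, the function $\log J(x,\vartheta(jt)/j)$ tends uniformly to zero, while $\lambda'/\lambda\leq-c<0$. So for large $j$ the $g_j$-area form of the leaves has negative $t$-derivative, from $t=-\delta$ up to the tip of the cap. By the maximum principle at a minimum of $t$, every closed minimal surface in $M_j$ meets the compact set $X_0$ obtained by deleting the collars from $X$.

The functions $J_j$ are uniformly positive and bounded in $C^1$. Since $\partial_tJ(\cdot,0)=0$, they converge locally in $C^1$ to $J(x,\min\{t,0\})$. Call the limit metric $g_\infty$. Its leaves with $t\geq0$ are minimal.

To prove (2), let $S_j\subset M_j$ be connected closed minimal surfaces of area at most $\Lambda$, along a sequence $j\to\infty$. Their $\bar g_j$-mean curvature is uniformly bounded, and the metrics $\bar g_j$ have uniformly bounded geometry. By the monotonicity formula the $S_j$ have bounded diameter. By Allard's compactness theorem, a subsequence converges to an integral varifold $\mu$, and it converges to $\spt\mu$ in the Hausdorff sense. The varifold $\mu$ is $g_\infty$-stationary. Its support is compact and connected, and it meets $X_0$.

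Suppose that the maximum $t_*$ of $t$ on $\spt\mu$, in some end, is non-negative. If $t_*>0$, then $g_\infty$ is smooth near the leaf $\{t=t_*\}$. If $t_*=0$, then near this leaf $\mu$ is also stationary for any smooth extension of $g$, because the two metrics agree to first order on $\spt\mu$. In both cases a stationary integral varifold touches a closed minimal surface from one side. By the strong maximum principle \cite[Theorem 4]{White10}, that surface is a connected component of $\spt\mu$. This is impossible, as $\spt\mu$ is connected and meets $X_0$. So $\spt\mu\subset\inte X$, and (2) follows.

For (3) it suffices to treat $\bar g_j$, which is uniformly equivalent to $g_j$. The manifold $(M_j,\bar g_j)$ is obtained from $(M_2,\bar g_2)$ by lengthening each product cylinder $\Sp^2\times[1,2]$ by $R=j-2\geq1$. We describe the construction on one cylinder. It is done simultaneously on the others.

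Let $\{S_y\}_{y\in P}$ be the family of round spheres from Section \ref{secStack}, transported to $M_2$ by a diffeomorphism. By compactness, $P$ has a finite open cover $\{P_i\}$ with the following property. For each $i$ there are a disk $B_i\subset\Sp^2$ and an interval $T_i\subset(1,2)$ such that $S_y$ misses $B_i\times T_i$ for all $y\in P_i$. After shrinking them, we may assume that the $T_i$ are pairwise disjoint.

Let $\{\phi_i\}$ be a partition of unity subordinate to the cover. Let $\psi_i:P\to[0,1]$ be supported in $P_i$ and equal to $1$ on $\spt\phi_i$. Let $\zeta_i(t)\in[0,1]$ and $\xi_i(t)\geq0$ be supported in the interior of $T_i$, with $\int\xi_i=1$ and $\zeta_i=1$ near $\spt\xi_i$. Let $z$ be a stereographic coordinate on $\Sp^2$ with its pole at the center of $B_i$. We first squeeze, by applying on each $\Sp^2\times T_i$ the map
$$(z,t)\mapsto\big(\,[1-(1-R^{-1})\psi_i(y)\zeta_i(t)]\,z,\ t\,\big).$$
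We then stretch, by applying
$$(z,t)\mapsto\Big(z,\ t+R\sum_i\phi_i(y)\int_1^t\xi_i\Big).$$
The composition extends to a diffeomorphism $f_y:M_2\to M_j$. The family $y\mapsto f_y$ is homotopic to a constant one, since we can deform each $\psi_i$ to zero and the $\phi_i$ to constants. Hence $\{f_y(S_y)\}$ detects $\alpha^4$.

The map $f_y$ is a local isometry outside the slabs $\Sp^2\times T_i$ with $y\in P_i$. On the part of $S_y$ in such a slab, $|z|\leq C$, so the squeezing has bounded differential there. Where the stretching is not a translation, $\psi_i\zeta_i=1$ locally, and the singular values of $df_y$ are at most $C/R$, $C/R$ and $CR$. In all cases $f_y$ multiplies the area element of $S_y$ by at most a constant independent of $R$ and $y$. This proves (3).
\end{proof}

We also need the long time behavior of mean-convex flows. The following statement combines White's theory of the level set flow \cite{White00} with the flow with surgery. See \cite[Theorems 3.2 and 5.11]{GLV}, and also \cite{BH}.

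\begin{theorem}\label{thmFlow}
Let $K$ be a compact region with strictly mean-convex boundary in a closed $3$-manifold, and suppose that $K$ contains a closed minimal surface. There is a mean-convex flow with surgery starting at $K$ that is smooth after finitely many surgeries. Its boundary converges smoothly, with multiplicity one or two, to a non-empty stable minimal surface $\Gamma$ with $\Area(\Gamma)\leq\Area(\partial K)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thmChamber}}

\begin{proof}
We may assume that the set $\mathcal S$ of minimal spheres in $\inte X$ is finite. Suppose that a stable member of $\mathcal S$ has a contracting collar on one side. Then the part of $X$ on that side is a chamber with fewer interior minimal spheres. Repeating this, we may assume that every stable member of $\mathcal S$ is expanding.

Let $M_j$ be given by Proposition \ref{propCap}. For each $\Lambda$ and all large $j$, the minimal spheres of $M_j$ of area at most $\Lambda$ belong to $\mathcal S$. Moreover $g_j=g$ on fixed collars of all members of $\mathcal S$.

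\begin{claim*}
Any two members of $\mathcal S$ intersect.
\end{claim*}

Suppose that $S,S'\in\mathcal S$ are disjoint. Take $\Lambda=\Area(S)+\Area(S')$ and $j$ large. Both spheres have expanding collars on each side. Pushing them into the region of $M_j$ between them gives a strictly mean-convex region $K\simeq\Sp^2\times[0,1]$ with $\Area(\partial K)<\Lambda$. Minimizing area in homology shows that $K$ contains a closed minimal surface.

Apply Theorem \ref{thmFlow}. Surgeries turn spheres into spheres, and closed surfaces in $M_j$ are two-sided. So each component $\Gamma'$ of the limit is a stable minimal sphere of area less than $\Lambda$. Thus $\Gamma'\in\mathcal S$, and $\Gamma'$ is expanding. However, at late times the flow contains a graph over $\Gamma'$, disjoint from it, whose mean curvature vector points towards $\Gamma'$. Where $|t|$ is smallest on this graph, it touches a leaf of the expanding collar and violates the maximum principle. This proves the claim.

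\begin{claim*}
No member of $\mathcal S$ is stable.
\end{claim*}

Suppose that $\Sigma\in\mathcal S$ is stable and has area $A$. For each $m\geq m_0$, apply Proposition \ref{propStack} in $M_j$, with $j$ large in terms of $\Lambda=mA+C_0$. The constants $m_0$ and $C_0$ do not depend on $j$. By the first claim only one sphere appears in the sum. Hence, for every $m\geq m_0$, the interval $(mA,mA+C_0/m]$ contains an integer multiple of one of the finitely many numbers $\Area(S)$, $S\in\mathcal S$.

Fix $B>0$ and consider the integers $m$ for which this interval contains a multiple of $B$. If $A/B$ is rational, there are finitely many of them. If $A/B$ is irrational, they have density zero, by equidistribution. Finitely many sets of density zero cannot contain all large integers. This proves the second claim.

Finally, take $\Lambda>\sup_jL_4(M_j)$ and $j$ large. By Theorem \ref{thmMinmax}(2) and the two claims, each $L_i(M_j)$ is the area of a single member of $\mathcal S$. By Theorem \ref{thmMinmax}(3), these four areas are different.
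\end{proof}

\section{Counting minimal spheres}\label{secCount}

The surfaces along which we cut are provided by the following theorem of Meeks--Yau.

\begin{theorem}\label{thmMY}\cite[Theorem 7]{MY}
Let $M$ be a closed Riemannian $3$-manifold. As a $\pi_1(M)$-module, $\pi_2(M)$ is generated by finitely many maps, each of least area in its homotopy class. Each map is an embedding or a double cover of an embedded projective plane, and any two of the images are disjoint or equal.
\end{theorem}

\subsection{Proof of Theorem \ref{thmCount}}

\begin{proof}
For (1) we may assume that $M$ has finitely many minimal spheres. Suppose that Theorem \ref{thmMY} gives $s$ distinct spheres and $p$ distinct projective planes. Cut $M$ along them to obtain $c\geq1$ pieces, and cap the pieces with balls to obtain closed manifolds $N_1,\dots,N_c$. Then $M$ is the connected sum of the $N_i$, of $p$ copies of $\RP^3$, and of $s-c+1$ copies of $\Sp^2\times\Sp^1$.

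The lifts of the cutting surfaces are spheres that separate the universal cover $\widetilde M$ and generate $H_2(\widetilde M)$. Collapsing what lies beyond a lift of the $i$-th piece gives a map $\widetilde M\to\widetilde N_i$. This map is onto on $H_2$ and kills all these generators. So $\pi_2(N_i)=0$, and $N_i$ is irreducible by the Poincar\'e conjecture. Uniqueness of the prime decomposition gives $l=s-c+1$ and $c\geq k$. Therefore
$$s\geq l+\max\{k-1,0\}.$$

Suppose now that $M$ is $\Sp^3$ or a connected sum of copies of $\Sp^2\times\Sp^1$. Then $p=0$ and every $N_i$ is a $3$-sphere. The $s$ spheres minimize area in their homotopy classes, so they have no expanding collar, whose leaves would have smaller area. Their collars are thus contracting, and each piece is a chamber. Theorem \ref{thmChamber} gives four more minimal spheres in the interior of a piece, for a total of at least $l+4$.

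For (2), geometrization and the hypothesis imply that each irreducible summand of $M$ has a metric of constant curvature $1$ or $-1$. We choose the blocks of Section \ref{secNecks} as follows.
\begin{enumerate}
\item[(a)] If $k\geq1$, take the $k$ summands counted by $k$, and join them in a chain by $k-1$ necks.
\item[(b)] If $k=0$ and $M$ has a summand $\RP^3$, take one round $\RP^3$.
\item[(c)] Otherwise, take one copy of $N_0$.
\end{enumerate}
In each case add $l$ necks joining a block to itself, and one twisted neck for each summand $\RP^3$ not yet accounted for. With the gluing isometries chosen according to the orientations, the result is diffeomorphic to $M$. By Proposition \ref{propAssembled} it has exactly $n(M)$ minimal spheres. If no block is hyperbolic, Lemma \ref{lemNeck} allows the scalar curvature to be positive.
\end{proof}

\subsection{Proof of Corollary \ref{corMore}}

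\begin{proof}
A strictly stable minimal sphere divides $\Sp^3$ into two chambers, and each has four minimal spheres in its interior. Two copies of $N_0$ joined by one neck have exactly nine minimal spheres, by Proposition \ref{propAssembled}. This proves (1).

For (2), take a bumpy metric of positive Ricci curvature on $\Sp^3$ \cite{White91}. By \cite{CS} it has finitely many closed minimal surfaces of genus at most $\gamma$. Let $F$ be a point on none of them, and replace a small ball around $F$ by the half neck of Lemma \ref{lemNeck}. We obtain a $3$-ball of positive scalar curvature whose boundary $\{s=0\}$ is totally geodesic.

Let $\Sigma$ be a connected free boundary minimal surface of genus at most $\gamma$ in this ball. As in Proposition \ref{propAssembled}, Theorem \ref{thmShield} confines $\Sigma$ to the slightly extended half neck. Since $\Sigma$ meets the boundary orthogonally, $s$ has a positive interior maximum on it. This contradicts the maximum principle.
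\end{proof}

\end{document}
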